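\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MCM}{\mathrm{MCM}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inv}{Inv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\numberwithin{equation}{section}

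\title{Cluster monomials of all Grassmannians are webs and forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for all $k$ and $n$, that every cluster monomial of the Grassmannian $\Gr(k,n)$ is the invariant of a single planar $\SL_k$-web, and that every cluster variable is the invariant of a tree. These are the two presentations predicted by the Fomin--Pylyavskyy conjectures in higher rank. The proof uses generically free graded modules over $\C[x,y]/(x^k)$ and lets $k$ vary. Along the way, we write each cluster variable of degree $d$ as one determinant, attached to a closed gallery of $d^2-1$ steps in the flag variety of $\C^d$.
\end{abstract}

\maketitle

\section{Introduction}

The homogeneous coordinate ring $\cA_{(k,n)}$ of the Grassmannian $\Gr(k,n)$ is the ring of $\SL_k$-invariants of $n$ vectors $v_1,\dots,v_n\in\C^k$. Scott \cite{Scott} showed that it is a cluster algebra. Its cluster variables are defined by a recursion which, apart from the cases of finite type, never ends. It is a basic problem to say what kind of invariants this recursion produces.

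For $k=3$, Fomin and Pylyavskyy \cite[Conjectures 9.3 and 10.1]{FP} proposed an answer in terms of tensor diagrams. A cluster monomial should be given by a single diagram in two ways: by a planar web, which may have cycles, and by a forest, which may have crossings. For a cluster variable the forest should be a tree. The same is expected for every $k$. Chang, Duan, Fraser, and Li \cite[Section 6]{CDFL} suggest the planar statement for $k\geq4$, and Ren, Spradlin, and Volovich \cite[Section 3]{RSV} use both presentations as a working conjecture in the study of scattering amplitudes.

Fraser \cite{Fraser} treated $\Gr(3,9)$ and $\Gr(4,8)$, using that they have finite mutation type. Le and Y{\i}ld{\i}r{\i}m \cite{LY} describe cluster variables of degree two by webs, and \cite{BCGMMW} gives further evidence in low degree. To our knowledge, $\Gr(4,8)$ is the only Grassmannian with $k,n-k\geq4$ for which either presentation was known in all degrees. We establish both in general.

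\begin{thma}[Theorem \ref{T:web}]
For all $k$ and $n$, every cluster monomial of $\cA_{(k,n)}$ is, up to sign, the invariant of a single planar $\SL_k$-web.
\end{thma}

\begin{thmb}[Theorem \ref{T:tree}]
For all $k$ and $n$, every cluster variable of $\cA_{(k,n)}$ is, up to sign, the invariant of a tree. Hence every cluster monomial is, up to sign, the invariant of a forest.
\end{thmb}

In classical language, Theorem B says that every cluster variable has a Cayley factorisation: it is built from $v_1,\dots,v_n$ by meets and joins alone, without sums or divisions.

Our starting point is the idea of August, Cheung, Faber, Gratz, and Schroll \cite{ACFGS}. They replace the curve $x^k=y^{n-k}$ of Jensen, King, and Su \cite{JKS} by the thick line $x^k=0$. Pl\"ucker coordinates become generically free graded modules of rank $1$ over $R_k=\C[x,y]/(x^k)$, and compatibility becomes rigidity. In this model the number $n$ plays no role, and a module of any rank is a flag in a free $\C[t]/(t^k)$-module, where $t=xy$. We use it to compare different values of $k$, since the relation $t^{mk}=0$ deforms into $m$ copies of the relation $t^k=0$. A rigid module over $R_k$ gives a rigid module over each $R_{mk}$, and rigidity controls the deformation. This leads to the following result, from which Theorems A and B are derived.

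\begin{thmc}[Theorems \ref{T:det} and \ref{T:gallery}, Lemma \ref{L:tree}]
Let $f$ be a cluster monomial of degree $d$. There are subspaces $N_1,\dots,N_n\subseteq\C^d$ such that, in suitable bases,
\[
f=\det\Bigl(\bigoplus\nolimits_i N_i\longrightarrow\C^d\otimes\C^k,\quad N_i\ni u\mapsto u\otimes v_i\Bigr).
\]
If $f$ is a cluster variable, these subspaces lie on a closed gallery of complete flags with exactly $d^2-1$ steps.
\end{thmc}

The bound on the gallery extends the noncrossing condition of \cite[Theorem B]{ACFGS} from rank $1$ to higher rank, see Section \ref{S:example}. A gallery this short has no moduli. Writing it in a normal form gives the tree, and approaching it from a planar chart gives the web.

Several tools are borrowed. The basis of Section \ref{S:basis} is dual to the Satake basis of Fontaine, Kamnitzer, and Kuperberg \cite{FKK}. Its behaviour under fusion, Chevalley operators and rotation goes back to \cite{BKK,BGL,FK}; we give direct proofs in the form we need. The determinant in Theorem C is a semi-invariant in the sense of Schofield \cite{Schofield}, and the expansion of such determinants into webs follows Fraser, Lam, and Le \cite{FLL}. The normal form uses Deodhar's decomposition \cite{Deodhar}, in the spirit of Ringel's theorem that exceptional modules are tree modules \cite{Ringel}.

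The conjectures of \cite{FP,RSV} also predict a converse, namely that every invariant with both presentations is a cluster monomial. We do not prove this, nor do we study the arborization algorithm of \cite{FP}.

\section{Preliminaries}

\subsection{Grassmannian Cluster Algebras}

Let $V=\C^k$, so that $\cA_{(k,n)}=\C[V^n]^{\SL(V)}$. A \emph{type of rank $d$} is a sequence $a=(a_1,\dots,a_n)$ with $0\leq a_i\leq d$ and $\sum a_i=kd$. We write $\cA(a)$ for the part of $\cA_{(k,n)}$ of multidegree $a$. Its elements have degree $d$ in the Pl\"ucker coordinates $p_I$. We often fix $d$ and let $k$ and $n$ vary with $a$.

The dimension of $\cA(a)$ is the Kostka number $K_{(d^k),a}$. By standard monomial theory, the polynomials in $\cA(a)$ with integer coefficients are the integer combinations of Pl\"ucker monomials. Such a polynomial is \emph{primitive} if its coefficients have no common factor. We count frozen variables as cluster variables. The ring $\cA_{(k,n)}$ is factorial, and its cluster variables are irreducible \cite[Theorem 1.3]{GLSfact}.

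\subsection{Webs and Trees}

A \emph{diagram} is a finite directed graph without directed cycles, with edges labelled by $0,\dots,k$. An edge labelled $b$ carries $\Lambda^bV$. Each trivalent vertex is the multiplication or the comultiplication of $\Lambda V$. A univalent vertex is either a \emph{leaf}, which supplies some $v_i$ to an edge labelled $1$, or it identifies $\Lambda^0V$ or $\Lambda^kV$ with $\C$. Composing these maps gives the \emph{invariant} of the diagram, cf.\ \cite{CKM}.

\begin{definition}
A diagram is a \emph{planar web} if it can be drawn in a disc without crossings, with its leaves on the boundary in the cyclic order $v_1,\dots,v_1,\dots,v_n,\dots,v_n$. It is a \emph{tree} or a \emph{forest} if its underlying undirected graph is one.
\end{definition}

If we root a tree and identify $\Lambda^bV^*$ with $\Lambda^{k-b}V$, then each trivalent vertex becomes a meet or a join. All our diagrams will be \emph{ladders}: they consist of $d$ parallel uprights, joined by rungs, with leaves attached to the uprights.

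\begin{lemma}\label{L:ladder}
Take a sequence of elementary matrices in $\SL_d$, the $j$-th sending $e_{p_j}$ to $e_{p_j}+s_je_{q_j}$, and let $g_j$ be the product of the first $j$. Consider a wedge product of $kd$ vectors of the form $g_je_p\otimes v_i$, as an element of $\Lambda^{kd}(\C^d\otimes V)=\C$. Its coefficient of $\prod s_j^{h_j}$ is zero or, up to sign, the invariant of a ladder. The $j$-th rung joins the uprights $p_j$ and $q_j$ and has label $h_j$, and the vector $g_je_p\otimes v_i$ gives a leaf $v_i$ on the upright $p$ between the rungs $j$ and $j+1$.
\end{lemma}

\begin{proof}
Order the vectors by $j$. The product is obtained from $1\in\Lambda(\C^d\otimes V)=(\Lambda V)^{\otimes d}$ by applying the elementary matrices and multiplications by vectors $e_p\otimes v_i$. Such a multiplication attaches a leaf. The $j$-th matrix acts as $\sum_h\pm s_j^h$ times the map which splits $\Lambda^hV$ off the factor $p_j$ and multiplies it into the factor $q_j$. The signs depend only on the labels.
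\end{proof}

\subsection{Generically Free Modules as Polygons}

Let $\cO=\C[[t]]$ and $K=\C((t))$.

\begin{definition}
A \emph{polygon} of type $a$ is a chain of $\cO$-lattices $L_0\supseteq L_1\supseteq\dots\supseteq L_n=t^kL_0$ in $K^d$ with $tL_{i-1}\subseteq L_i$ and $\dim L_{i-1}/L_i=a_i$.
\end{definition}

Put $L_i=L_0$ for $i<0$ and $L_i=L_n$ for $i>n$. The spaces $M_i=L_{i-1}/L_n$ form a graded $R_k$-module $M$, on which $x$ acts by $t$ and $y$ by inclusion. It is maximal Cohen--Macaulay and generically free of rank $d$, so it lies in the category $\MCM^0_\Z R_k$ of \cite{ACFGS}. We use the letter $M$ for the polygon too. For $d=1$ the type is the indicator function of a $k$-subset $I$, and $M$ is the module attached to $p_I$ in \cite[Theorem A]{ACFGS}. Read cyclically, polygons are also exactly the objects of the category of \cite[Section 3]{JKS}.

The polygons of type $a$ with $L_0=\cO^d$ form a projective scheme $\cP(a)$ of flags in $(\cO/t^k)^d$. By Spaltenstein \cite{Spaltenstein}, it has $K_{(d^k),a}$ irreducible components, all of dimension
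\[
\delta(a)=\tfrac12\sum\nolimits_i a_i(d-a_i).
\]
The isomorphism classes are the orbits of $G=\GL_d(\cO)$. With $\End(M)=\bigcap_i\End_\cO(L_i)$, the orbit of $M$ has dimension $\dim_\C\End_\cO(L_0)/\End(M)$. We call $M$ \emph{open} if this dimension is $\delta(a)$. In that case $M$ lies on a unique component $Z_M$.

The Zariski tangent space of $\cP(a)$ at $M$, modulo that of the orbit, classifies first order deformations. It is therefore $\Ext^1(M,M)$, in either of the two categories. Deforming $L_i$ by $1+\epsilon\phi_i$ gives
\begin{equation}\label{E:ext}
\Ext^1(M,M)=\frac{\{(\phi_i)_{i\in\Z/n}\mid(\phi_i-\phi_{i-1})L_i\subseteq L_{i-1},\ (\phi_i-\phi_{i-1})tL_{i-1}\subseteq L_i\}}{\{(\phi+\psi_i)_i\mid\psi_i\in\End_\cO(L_i)\}},
\end{equation}
where $\phi,\phi_i\in\End_K(K^d)$. We call $M$ \emph{rigid} if this space vanishes. Rigid polygons are open. By \cite[Theorem B]{ACFGS}, a sum of polygons of rank $1$ is rigid precisely when the $k$-subsets are pairwise noncrossing. This gives a rigid polygon for Scott's initial cluster, and we use the following result to mutate it.

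\begin{theorem}[{\cite[Sections 4, 5 and 9]{JKS}}]\label{T:JKS}
There is a polygon $M_f$ for each cluster monomial $f$, with the following properties.
\begin{enumerate}
\item For $f=p_I$ it is the polygon of rank $1$ given by $I$.
\item Each $M_f$ is rigid, and $M_{fg}=M_f\oplus M_g$ for monomials $f,g$ in one cluster.
\item If $ff'=P_++P_-$ is an exchange relation, then $\Ext^1$ between $M_f$ and $M_{f'}$ is one dimensional in each direction. The two non-split extensions have middle terms $M_{P_+}$ and $M_{P_-}$.
\end{enumerate}
\end{theorem}

\section{Determinants from Rigid Modules}

In this section we attach an invariant $\rho_M$ to every open polygon $M$. We show that these invariants include the cluster monomials, and that $\rho_M$ is a determinant when $M$ is rigid.

\subsection{Construction}\label{S:basis}

Let $H=\C[\xi]/(\xi^d)$, and let $E=H^*$ with the basis $e_1,\dots,e_d$ dual to the powers of $\xi$. Write $\Lambda^aE=\bigotimes_i\Lambda^{a_i}E$, and let $\Inv(a)\subseteq\Lambda^aH$ be the space of $\SL(E)$-invariant linear forms on it. For $\omega=\omega_1\otimes\dots\otimes\omega_n$, apply the map $u\mapsto u\otimes v_i$ to $\omega_i$ and multiply the results in $\Lambda(E\otimes V)$. This defines a linear map
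\[
c\colon\Lambda^aE\longrightarrow\cA(a).
\]
It is $\SL(E)$-invariant, and every Pl\"ucker monomial is, up to sign, the image of a basis tensor. By the Pieri rule, $\dim\Inv(a)=K_{(d^k),a}$. Hence $c$ identifies $\cA(a)$ with $\Inv(a)^*$.

A \emph{list} is a sequence $N=(N_1,\dots,N_n)$ of subspaces of $E$. If $\omega_i$ spans $\Lambda^{a_i}N_i$, then $c(\omega)$ is the determinant in Theorem C. We denote it by $c(N)$ when a non-zero scalar does not matter.

For $z\in\C^n$ let $\cX_z(a)$ be the variety of chains of $\C[t]$-modules
\[
\C[t]^d=L_0\supseteq\dots\supseteq L_n,\qquad(t-z_i)L_{i-1}\subseteq L_i,\quad\dim L_{i-1}/L_i=a_i.
\]
These form a tower of Grassmann bundles over $\C^n$, of relative dimension $2\delta(a)$, and $\cP(a)\subseteq\cX_0(a)$. Put $Q_i=L_{i-1}/L_i$. The bundles $L_i/(t-\lambda)L_i$ all have the same class in $K$-theory, so their Chern classes are trivial. Thus $H^*(\cX_z(a))=\bigotimes_iH^*(\Gr(a_i,d))$, generated by the Chern classes of the $Q_i$. Multiplication by the Vandermonde determinant in the Chern roots of each $Q_i$ identifies this space with $\Lambda^aH$, independently of $z$.

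\begin{definition}
For a component $Z$ of $\cP(a)$, let $\theta_Z\in\Lambda^aH$ be its class in $H^*(\cX_0(a))$.
\end{definition}

We need two operations on cycles. For the first, let $a'=(\dots,a_i+r,a_{i+1}-r,\dots)$. Let $D_i^{(r)}\colon\Lambda^aE\to\Lambda^{a'}E$ split $\Lambda^rE$ off the factor $i+1$ and multiply it into the factor $i$. Let $C$ be the smooth variety of pairs $(L,L')\in\cX_0(a)\times\cX_0(a')$ which agree except that $L'_i\subseteq L_i$. Denote its projections by $\pi$ and $\pi'$.

\begin{lemma}\label{L:corr}
Up to sign, $\pi_*\pi'^*$ is the transpose of $D_i^{(r)}$. It sends each $\theta_{Z'}$ to an integer combination of those $\theta_Z$ with $Z\subseteq\pi(\pi'^{-1}Z')$.
\end{lemma}

\begin{proof}
Let $\xi,\zeta,\eta$ be the sets of Chern roots of $L_{i-1}/L_i$, $L_i/L_i'$ and $L_i'/L_{i+1}$. In the bundle of rank $r$ quotients of $Q_{i+1}$ over $\cX_0(a)$, the variety $C$ is the zero scheme of $t\colon L_{i-1}/L_i\to L_i/L'_i$, and it has the expected codimension. So $\pi_*\pi'^*$ sends $f(\xi\cup\zeta;\eta)$ to
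\[
\pm\sum f(\xi\cup\zeta;\eta)\,\frac{\prod(\xi_p-\zeta_q)}{\prod(\zeta_q-\eta_s)},
\]
summed over the ways to divide the roots of $Q_{i+1}$ into $\zeta$ and $\eta$. After multiplication by the Vandermonde determinants, this is comultiplication followed by multiplication. The second claim follows by using the refined pullback of $[Z']$, since $\dim C=\delta(a)+\delta(a')$.
\end{proof}

For the second operation, let $a$ be a shuffle of two types $a^1,a^2$ of rank $d$, with sums $k_1d$ and $k_2d$. Let $z(\epsilon)$ be $0$ at the positions of $a^1$ and $\epsilon$ at those of $a^2$. For $\epsilon\neq0$, localising at the two points gives $\cX_{z(\epsilon)}(a)\cong\cX_0(a^1)\times\cX_0(a^2)$, compatibly with the bundles $Q_i$.

\begin{lemma}\label{L:fusion}
Let $Z_j$ be a component of $\cP(a^j)$. The limit of $Z_1\times Z_2$ as $\epsilon\to0$ is a sum of components of $\cP(a)$, and its class is the corresponding shuffle of $\theta_{Z_1}\otimes\theta_{Z_2}$.
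\end{lemma}

\begin{proof}
The condition $L_n=t^{k_1}(t-\epsilon)^{k_2}L_0$ is closed, $\delta$ is additive, and cycle classes are constant in flat families.
\end{proof}

\begin{proposition}\label{P:basis}
The $\theta_Z$ form a basis of $\Inv(a)$. The dual basis, defined by $c(\omega)=\sum_Z\theta_Z(\omega)\rho_Z$, is a $\Z$-basis of the integer polynomials in $\cA(a)$. In particular each $\rho_Z$ is primitive.
\end{proposition}

\begin{proof}
The coefficient in $c(\omega)$ of a monomial in the coordinates of the $v_i$ is an invariant form in $\omega$, and these forms span $\Inv(a)$. Up to sign, each is obtained from $k$ copies of the generator of $\Lambda^dH$ by comultiplying each copy, shuffling the copies, and multiplying neighbouring factors. This generator is the class of the point $\cP((d))$. Multiplication and comultiplication are cases of Lemma \ref{L:corr}, as entries $0$ can be inserted or deleted. By Lemmas \ref{L:corr} and \ref{L:fusion}, each of the forms is thus an integer combination of the $\theta_Z$.

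There are $\dim\Inv(a)$ components, so the $\theta_Z$ are a basis of $\Inv(a)$, and the $\rho_Z$ have integer coefficients. Conversely the $\theta_Z$ are integral classes, so every Pl\"ucker monomial is an integer combination of the $\rho_Z$.
\end{proof}

For an open polygon $M$ we write $\theta_M$ and $\rho_M$ for the elements attached to $Z_M$.

\subsection{Moves and Rotation}

The map $D_i^{(r)}$ is equivariant, so it induces a map $\cA(a)\to\cA(a')$. For $0<i<n$, the \emph{positive move} at $i$ replaces $L_i$ by $tL_{i-1}+L_{i+1}$. The \emph{negative move} replaces it by $L_{i-1}\cap t^{-1}L_{i+1}$.

\begin{lemma}\label{L:move}
Let $M$ be open, and let $M^+$ be the result of the positive move at $i$. Then $M^+$ is open, and $\rho_{M^+}=\pm D_i^{(r)}\rho_M$ for the largest $r$ such that the right side is non-zero. The same holds for the negative move, with the roles of the factors $i$ and $i+1$ exchanged.
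\end{lemma}

\begin{proof}
Put $r=\dim L_i/(tL_{i-1}+L_{i+1})$. The coefficient of $\rho_{Z'}$ in $D_i^{(s)}\rho_M$ is, up to sign, the coefficient of $\theta_M$ in $\pi_*\pi'^*\theta_{Z'}$. For $s>r$ the fibre $\pi^{-1}(M)$ is empty, so all these coefficients vanish. For $s=r$ the fibre is the point $(M,M^+)$, so only components containing $M^+$ can occur.

Let $s=r$, and let $W\subseteq\cX_0(a')$ be the open set where $L_i'=tL_{i-1}+L_{i+1}$. Over $W$, the map $\pi'$ is a Grassmann bundle with fibres of dimension
\begin{equation}\label{E:drop}
r(a_i-a_{i+1}+r)=\delta(a)-\delta(a'),
\end{equation}
and $\pi$ is injective on $\pi'^{-1}W$. So the orbit of $M^+$ has dimension at least $\delta(a')$, and $M^+$ is open. Moreover $\pi$ maps $\pi'^{-1}(Z_{M^+}\cap W)$ birationally to $Z_M$, so the remaining coefficient is $\pm1$. For the negative move, argue in the same way with $\pi$ and $\pi'$ exchanged.
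\end{proof}

The \emph{rotation} of a polygon is $(L_1,\dots,L_n,t^kL_1)$. It induces a bijection $Z\mapsto Z'$ between the components of $\cP(a)$ and those of $\cP(a_2,\dots,a_n,a_1)$, and it preserves openness. The next lemma is due to Fontaine and Kamnitzer \cite{FK}.

\begin{lemma}\label{L:rot}
Moving the first tensor factor to the end sends $\theta_Z$ to $\pm\theta_{Z'}$, and hence $\rho_Z$ to $\pm\rho_{Z'}$.
\end{lemma}

\begin{proof}
Let $\widehat Z\subseteq\cX_0(a_1,\dots,a_n,a_1)$ be given by $(L_0,\dots,L_n)\in Z$ and $L_{n+1}=t^kL_1$. Its class is $(\theta_Z\otimes1)\cdot\kappa$, where $\kappa$ is the class of the diagonal in the first and last Grassmannians.

The chains for which $(L_1,\dots,L_{n+1})$ is isomorphic to a point of $Z'$ form a subvariety of class $1\otimes\theta_{Z'}$, as one sees by moving $z_1$ away from $0$. Inside it, $\widehat Z$ is the locus where the subspace $tL_0/tL_1\cong Q_1$ of $L_1/tL_1$, which varies freely, equals $t^{1-k}L_n/tL_1\cong Q_{n+1}$. Since $L_1/tL_1$ has trivial Chern classes, the class of $\widehat Z$ is also $\pm(1\otimes\theta_{Z'})\cdot\kappa$. Now integrate both expressions over the last Grassmannian.
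\end{proof}

\subsection{Identification with Cluster Monomials}

\begin{lemma}\label{L:sum}
Let $M'$ and $M''$ be open polygons with the same $k$ and $n$. Then $\rho_{M'}\rho_{M''}$ is an integer combination of those $\rho_Z$ with $M'\oplus M''\in Z$. If $M'\oplus M''$ is open, then $\rho_{M'\oplus M''}=\pm\rho_{M'}\rho_{M''}$.
\end{lemma}

\begin{proof}
Let the types be $a',a''$, of ranks $d',d''$, and put $a=a'+a''$. For a decomposition $E=E'\oplus E''$ we have $c(\omega')c(\omega'')=\pm c(\omega'\wedge\omega'')$. So the coefficient of $\rho_Z$ in $\rho_{Z'}\rho_{Z''}$ is, up to sign, the coefficient of $\theta_{Z'}\otimes\theta_{Z''}$ in the component $\bar\theta$ of $\theta_Z$ in $\Lambda^{a'}H'\otimes\Lambda^{a''}H''$. As $\theta_Z$ is invariant, changing the decomposition only rescales $\bar\theta$.

Let $\C^*$ act on $\C^{d'}\oplus\C^{d''}$ with weights $1$ and $0$. In equivariant cohomology, $H$ is replaced by $\C[u,\xi]/((\xi-u)^{d'}\xi^{d''})$, which we identify with $H[u]$ using the powers of $\xi$. Lemmas \ref{L:corr} and \ref{L:fusion} hold equivariantly, with the same proofs. The proof of Proposition \ref{P:basis} then shows that the equivariant class of $Z$ is $\theta_Z$ itself.

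Set $u=1$, and decompose $H$ by the Chinese remainder theorem. Then $\bar\theta$ is the restriction of the equivariant class of $Z$ to the fixed component $\Phi=\cX_0(a')\times\cX_0(a'')$, multiplied by the mixed factors of the Vandermonde determinants. So it comes from the homology of $Z\cap\Phi\subseteq\cP(a')\times\cP(a'')$. Being invariant, it lies in the middle degree. Hence it is a combination of the classes of components $Z'\times Z''$ contained in $Z$. This proves the first claim. The second follows because a product of primitive polynomials is primitive.
\end{proof}

\begin{theorem}\label{T:cluster}
Every cluster monomial $f$ satisfies $f=\pm\rho_{M_f}$.
\end{theorem}

\begin{proof}
In rank $1$ the scheme $\cP(a)$ is a point, so the claim holds for Pl\"ucker coordinates. By Lemma \ref{L:sum}, it passes from the variables of a cluster to its monomials. It remains to consider an exchange relation $ff'=P_++P_-$ and to deduce the claim for $f'$ from the claims for $f$ and $P_\pm$.

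We first show that a component $Z$ through $M=M_f\oplus M_{f'}$ contains $M_{P_+}$ or $M_{P_-}$. The polygon $M$ is a proper degeneration of $M_{P_+}$, so it is not open. Let $\C^*$ scale the first summand, and choose a $\C^*$-stable slice $S$ to the orbit at $M$. Its tangent space is $\Ext^1(M,M)=\C^2$, with weights $1$ and $-1$. The stable germ $Z\cap S$ has positive dimension, so it contains a curve which $\C^*$ attracts to $M$ or repels from it. A general point of this curve is an extension of one summand by the other. It lies off the orbit of $M$, so it is non-split. By Theorem \ref{T:JKS} it is $M_{P_+}$ or $M_{P_-}$.

Lemma \ref{L:sum} now gives $f\rho_{M_{f'}}=\alpha P_++\beta P_-$ with $\alpha,\beta\in\Z$. Thus $f$ divides $(\beta-\alpha)P_-$. Since $f$ is prime and does not divide $P_-$, we get $\alpha=\beta$ and $\rho_{M_{f'}}=\alpha f'$. By Gauss's lemma $f'$ has integer coefficients, and so $\alpha=\pm1$.
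\end{proof}

\subsection{Thickening the Line}

For a type, a list or a pure tensor, the superscript $(m)$ means that each entry is repeated $m$ times in a row. Let $M$ be a polygon of type $a$, viewed as a chain of $\C[t]$-modules. Given $z_1,\dots,z_m\in\C$, let $\widetilde L_i$ be the pullback of $L_i$ along $t\mapsto(t-z_1)\cdots(t-z_m)$. Refine the resulting chain by the modules
\begin{equation}\label{E:refine}
\widetilde L_i+(t-z_1)\cdots(t-z_j)\widetilde L_{i-1},\qquad0\leq j\leq m.
\end{equation}
For $z=0$ this is a polygon $M^{(m)}$ of type $a^{(m)}$, and so a generically free module of rank $d$ over $R_{mk}$.

\begin{lemma}\label{L:thick}
If $M$ is rigid, then so is $M^{(m)}$.
\end{lemma}

\begin{proof}
A first order deformation of $M^{(m)}$ induces one of the chain $(\widetilde L_i)$, subject to $t^m\widetilde L_{i-1}\subseteq\widetilde L_i$. These are classified by the base change of \eqref{E:ext} along the flat map $t\mapsto t^m$, which is zero. So we may assume that the $\widetilde L_i$ are undeformed. Each intermediate lattice then contains the trivial deformation of $\widetilde L_i+t^j\widetilde L_{i-1}$, and hence equals it.
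\end{proof}

\begin{theorem}\label{T:det}
Let $M$ be rigid. There is a tensor $\omega=\omega_1\otimes\dots\otimes\omega_n$, with each $\omega_i$ decomposable, such that $\rho_{M^{(m)}}=c(\omega^{(m)})$ for all $m\geq1$.
\end{theorem}

\begin{proof}
Let $\mathcal R=\bigoplus_m\mathcal R_m$ be the ring of $\SL(E)$-invariant functions on the affine cone of such tensors. Evaluation at $\omega^{(m)}$ gives a surjection $\Inv(a^{(m)})\to\mathcal R_m$. Let $\chi_m$ be the linear form on $\Inv(a^{(m)})$ which takes the coefficient of $\theta_{M^{(m)}}$. We show that the $\chi_m$ define an algebra homomorphism $\mathcal R\to\C$.

The form $\chi_m$ is the pairing with a unique invariant tensor $\tau\in\Lambda^{a^{(m)}}E$. A positive move at a lattice \eqref{E:refine} with $0<j<m$ does nothing to $M^{(m)}$. By Lemma \ref{L:move}, the corresponding operator $D^{(1)}$ kills $\tau$. So in each block $(\Lambda^{a_i}E)^{\otimes m}\subseteq\Lambda(E\otimes\C^m)$, the tensor $\tau$ is a highest weight vector of weight zero for $\SL_m$, and hence invariant. By skew Howe duality, the $\SL_m$-invariants in $\Lambda^{ma_i}(E\otimes\C^m)$ form one irreducible $\GL(E)$-module, spanned by the $m$-th powers of decomposable vectors. Therefore $\chi_m$ factors through $\mathcal R_m$.

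For multiplicativity, apply \eqref{E:refine} with $m$ of the $z_j$ equal to $0$ and $m'$ equal to $\epsilon$, and put $g=t^m(t-\epsilon)^{m'}$. We obtain a section $\sigma$ of the family $\mathcal Q$, over the $\epsilon$-line, of chains which end in $g^kL_0$. Its value at $0$ is $M^{(m+m')}$. For $\epsilon\neq0$, the two localisations of $\sigma(\epsilon)$ are the pullbacks of $M^{(m)}$ and $M^{(m')}$ under changes of uniformiser. These changes form a connected group which normalises $G$, so they preserve open orbits. Thus $\sigma(\epsilon)\cong(M^{(m)},M^{(m')})$.

The smooth group scheme $\GL_d(\C[t]/g^k)$ over the $\epsilon$-line maps to $\mathcal Q$ by acting on $\sigma$. By Lemma \ref{L:thick}, this map is surjective on tangent spaces at the identity over $\epsilon=0$. So near $\sigma(0)$ the family $\mathcal Q$ is smooth over the line, and is covered by the orbits of the $\sigma(\epsilon)$. It follows that the limit of $Z_1\times Z_2$ in Lemma \ref{L:fusion} contains $M^{(m+m')}$ only if $Z_1=Z_{M^{(m)}}$ and $Z_2=Z_{M^{(m')}}$, and then with multiplicity one. This says that $\chi_{m+m'}(\theta_{Z_1}\theta_{Z_2})=\chi_m(\theta_{Z_1})\chi_{m'}(\theta_{Z_2})$.

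The quotient map from the cone to $\operatorname{Spec}\mathcal R$ is surjective, so the homomorphism is evaluation at some $\omega$. Then $c(\omega^{(m)})=\sum_Z\chi_m(\theta_Z)\rho_Z=\rho_{M^{(m)}}$.
\end{proof}

\section{Webs and Trees}

In this section we fix a cluster monomial $f=\prod_\alpha f_\alpha^{e_\alpha}$ of degree $d$, where the $f_\alpha$ are distinct cluster variables and $e_\alpha\geq1$. We put $M=M_f$ and $e=\sum e_\alpha$. Our aim is to prove the following two results.

\begin{theorem}\label{T:web}
Up to sign, $f$ is the invariant of a planar web.
\end{theorem}

\begin{theorem}\label{T:tree}
If $f$ is a cluster variable, then up to sign it is the invariant of a tree.
\end{theorem}

Both are clear for $d=1$, so we assume $d\geq2$. In Section \ref{S:tool} we introduce a count of the bends in a cyclic word of subspaces, and bound it using rigidity. In Section \ref{S:length} we turn this bound into a short closed gallery. Section \ref{S:normal} proves Theorem \ref{T:tree}, Section \ref{S:example} illustrates the case $d=2$, and Section \ref{S:planar} proves Theorem \ref{T:web}.

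\subsection{Bends}\label{S:tool}

Theorems \ref{T:cluster} and \ref{T:det} give a list $N^\alpha$ in a space $E^\alpha$ for each $f_\alpha$. For a subspace $0\neq E'\subsetneq E^\alpha$ we have
\[
\sum\nolimits_i\dim(N^\alpha_i\cap E')<k\dim E'.
\]
Indeed, the reverse strict inequality would make the determinant $f_\alpha$ vanish, and equality would make it reducible. So $N^\alpha$ is a stable point of a product of Grassmannians \cite[Theorem 11.1]{Dolgachev}, and a stable representation of the subspace quiver. The $N^\alpha$ have the same slope and are pairwise non-isomorphic. Hence the list $N=\bigoplus_\alpha N^\alpha\otimes\C^{e_\alpha}$ in $E$ has endomorphism algebra
\[
\cS=\prod\nolimits_\alpha\mathrm{Mat}_{e_\alpha}(\C).
\]
By Lemmas \ref{L:sum} and \ref{L:thick}, $c(N^{(m)})$ is a non-zero multiple of $\rho_{M^{(m)}}$ for every $m$.

A positive \emph{move} on a list replaces two neighbours $A,B$ by $A+B,A\cap B$. A negative move replaces them by $A\cap B,A+B$. On decomposable tensors, these are the effects of the last non-zero operators in Lemma \ref{L:move}. If $A$ and $B$ are comparable under inclusion, a move swaps them or does nothing, and we call it \emph{trivial}. A \emph{recipe} is a finite sequence of pairs of subspaces. A list is \emph{derived} from $N^{(m)}$ by a recipe if it is reached by rotations and moves, where the non-trivial moves are made at the pairs of the recipe, in order.

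\begin{lemma}\label{L:derived}
Fix a recipe and let $m$ be large. If $N'$ is derived from $N^{(m)}$ by this recipe, then $c(N')$ is a non-zero multiple of $\rho_{M'}$. Here $M'$ is the open polygon obtained from $M^{(m)}$ by the same rotations and moves.
\end{lemma}

\begin{proof}
By Lemmas \ref{L:move} and \ref{L:rot} and induction, it is enough to show that $c$ vanishes on none of the intermediate lists. Moves respect direct sums and preserve the total dimension in each summand. So we may replace $N$ by a stable summand. Up to order, an intermediate list consists of $N^{(m-b)}$ and subspaces $W_1,\dots,W_r$ of total dimension $bkd$, where $b$ and the $W_j$ do not depend on $m$.

Let $Y=\prod_i\Gr(a_i,E)$, and choose $\theta\in\mathcal R_1$ with $\theta(N)\neq0$. The orbit of $N$ is closed in the affine variety $\{\theta\neq0\}\subseteq Y$, and its stabiliser consists of scalars. These act trivially on the bundle $\bigotimes_j\Lambda^{\dim W_j}H\otimes\cO_Y(-b)$. So the bundle has an invariant section on the orbit whose value at $N$ does not vanish on $(W_1,\dots,W_r)$. By reductivity this section extends invariantly to $\{\theta\neq0\}$. For large $m$ its product with $\theta^m$ is regular on $Y$. It lifts to an invariant form which is non-zero on the list.
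\end{proof}

\begin{definition}
Let $w$ be a cyclic word whose letters are subspaces of $E$. It is \emph{attainable} if for every $h$ there is a recipe which, for all large $m$, derives from $N^{(m)}$ a list obtained from $w$ by repeating each letter at least $h$ times. A \emph{bend} of $w$ is a pair of incomparable neighbours $A,B$. We put
\[
b(w)=\sum_{\text{bends}}\dim\frac{A}{A\cap B}\cdot\dim\frac{B}{A\cap B}.
\]
\end{definition}

The word $N_1\cdots N_n$ is attainable. A word remains attainable if we double a letter, swap comparable neighbours, or insert $A\cap B$ and $A+B$ between neighbours $A,B$. For the last operation, start with $2h$ copies of each letter and make $h$ moves at the pair $A,B$, swapping the new letters aside each time.

\begin{proposition}\label{P:bends}
Every attainable word satisfies $b(w)\leq d^2-\sum_\alpha e_\alpha^2$.
\end{proposition}

\begin{proof}
Take a derived list $N'$ with $h=2$, rotated so that it begins and ends with copies of the same letter. The bends give disjoint pairs of neighbours in $N'$. Make a positive move at each of them. For large $m$, Lemma \ref{L:derived} gives open polygons $M'$ and $M''$ for the lists before and after these moves. Let $a'$ and $a''$ be their types. By \eqref{E:drop} we have $\delta(a')-\delta(a'')=b(w)$.

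Endomorphisms survive moves, so $\cS\subseteq\End(M')\subseteq\End(M'')$. The two polygons have the same lattice $L_0$, so comparing their orbits gives
\[
b(w)=\dim_\C\End(M'')/\End(M').
\]
Their lattices satisfy $tL'_i\subseteq L''_i\subseteq L'_i$, whence $t\End(M'')\subseteq\End(M')$. The algebra $\End(M'')/t\End(M'')$ has dimension $d^2$, and the semisimple algebra $\cS$ embeds in it. Thus $b(w)\leq d^2-\dim\cS$.
\end{proof}

\subsection{Length Bound}\label{S:length}

A \emph{closed gallery} of length $\ell$ is a sequence of complete flags $F_0,\dots,F_\ell=F_0$ in $E$, in which consecutive flags differ in exactly one member. The dimension of that member is the \emph{type} of the step.

\begin{theorem}\label{T:gallery}
There is a closed gallery of length at most $d^2-e$ such that $N_i$ is a member of $F_{j_i}$, for some $j_1\leq\dots\leq j_n$. Every endomorphism of $E$ which preserves all its flags lies in the diagonal subalgebra $\C^e\subseteq\cS$.
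\end{theorem}

\begin{proof}
Consider the attainable words which contain $N_1,\dots,N_n$ in this cyclic order. By Proposition \ref{P:bends}, we can restrict to those with $b(w)$ maximal, and then to those with the most bends. The bends cut such a word into \emph{runs}; a word without bends is one run. All the changes below only insert letters.

Each run is a chain of subspaces. Otherwise take a shortest segment $A,u,B$ of a run with $A$ and $B$ incomparable. The letters of $u$ are comparable with each other and with $A$ and $B$. Doubling and swapping turn the segment into $A,u,A,B,u,B$, which increases $b$.

Now choose $w$ so that also the sum, over all runs, of the number of distinct letters is maximal. Let $\Psi$ and $\Psi'$ be the sets of letters of two consecutive runs, which meet at the bend $A,B$. Without changing the bends, we can insert $A\cap B$ and $A+B$ into either run. We can also copy into $\Psi'$ any letter of $\Psi$ which is comparable with $B$, and symmetrically. By maximality, all these letters are there already.

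Suppose that $A'\in\Psi$ is different from $A$ and incomparable with $B$. Then $A\cap B\subsetneq A'\subsetneq A+B$. Insert $A'$ between $A$ and $B$, and then insert $A'\cap B$ and $A'+B$. By swaps we arrange these letters as
\[
A,\ A'+B,\ A'\cap B,\ A',\ B\quad\text{if }A'\subset A,\qquad
A,\ A'\cap B,\ A'+B,\ A',\ B\quad\text{if }A'\supset A.
\]
In each case the old bend is replaced by two bends. By the modular law, their contributions to $b$ add up to that of $A,B$. This contradicts the choice of $w$. The same argument applies to $\Psi'$, and we conclude that $\Psi\setminus\{A\}=\Psi'\setminus\{B\}$.

After adding $0$ and $E$, the runs are thus flags, and consecutive ones differ by replacing the successive members $A\cap B\subset A\subset A+B$ by $A\cap B\subset B\subset A+B$. The isomorphisms $A/(A\cap B)\cong(A+B)/B$ and $(A+B)/A\cong B/(A\cap B)$ match their subquotients. All letters are $\cS$-submodules, and these isomorphisms are $\cS$-linear.

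Going once around the word permutes the subquotients. For each cycle of this permutation, choose in one subquotient an $\cS$-composition series which is invariant under the return map, and transport it along the cycle. Its factors are the modules $\C^{e_\alpha}$; refine each by its standard flag. Every run is now refined to a complete flag. Across a bend $A,B$, the two complete flags are joined by $\dim(A/A\cap B)\dim(B/A\cap B)$ steps. We obtain a closed gallery of length $b(w)$.

Finally, for each $\alpha$ choose one factor $\C^{e_\alpha}$ in one flag. Insert a detour of $e_\alpha(e_\alpha-1)$ steps from its standard flag to the opposite flag and back. By Proposition \ref{P:bends}, the total length is at most $d^2-e$. An endomorphism which preserves all the flags preserves $N$, so it lies in $\cS$. The detours force it to be diagonal.
\end{proof}

\subsection{Normal Form}\label{S:normal}

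Put $\nu=d(d-1)/2$.

\begin{lemma}\label{L:tree}
Take a closed gallery of length $\ell\leq d^2-1$, and suppose that only scalars preserve all its flags. Then $\ell=d^2-1$, and there are a tree $\Gamma$ on $\{1,\dots,d\}$ and bases $\mathbf u_0,\dots,\mathbf u_\ell$ of $E$ with the following properties.
\begin{enumerate}
\item Every member of $F_j$ is spanned by a subset of $\mathbf u_j$.
\item The basis changes at exactly one step for each edge $pq$ of $\Gamma$. At that step, $u_p$ is replaced by $u_p+u_q$.
\item The product of the simple transpositions given by the types of the steps is a $d$-cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
If step $j$ has type $r$, then $F_{j-1}$ and $F_j$ define two lines in the plane $F_j^{r+1}/F_j^{r-1}$. The flag $F_0$ induces a further line in this plane. Call the step \emph{up} if that line is the line of $F_{j-1}$, \emph{down} if it is the line of $F_j$, and \emph{level} otherwise. The length of the relative position to $F_0$ changes by $1$, $-1$ and $0$ respectively. So there are equally many up and down steps, say $\alpha$. With $\beta$ level steps we have $\ell=2\alpha+\beta$.

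Let $G_j\subseteq\GL(E)$ be the stabiliser of $F_0,\dots,F_j$, and let $U_j$ be its group of unipotent elements. At each step their dimensions drop by at most one. At a down step neither group changes. At a level step $U_j=U_{j-1}$, because a unipotent map which fixes two lines in a plane is the identity. Hence $\alpha\geq\nu$ and $\alpha+\beta\geq\nu+d-1$, which gives $\ell\geq d^2-1$. So equality holds throughout. There are $d-1$ level steps, $\dim G_j$ drops at each of them, and $\dim U_j$ drops at each up step.

We construct the bases in turn, all with $F_0^r=\langle u_1,\dots,u_r\rangle$. At step $j$, let $u_p,u_q$ span the plane, with $u_p$ spanning the line of $F_{j-1}$. The line induced by $F_0$ is spanned by $u_{\min(p,q)}$.
\begin{itemize}
\item At a down step the new line is spanned by $u_q$, and we keep the basis.
\item At an up step $U_{j-1}$ acts transitively on the lines other than $\langle u_p\rangle$. We apply one of its elements to all the bases so far, so that the new line is spanned by $u_q$, and keep the basis.
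\item At a level step $q<p$, and the new line is spanned by $u_p+\lambda u_q$ with $\lambda\neq0$. This vector replaces $u_p$.
\end{itemize}
At a level step, an element of $G_{j-1}$ fixes the new line exactly when its diagonal entries $p$ and $q$ agree. As the dimension drops, this equation does not follow from those of the earlier level steps. So the $d-1$ pairs $pq$ form a tree, and by rescaling we can make every $\lambda$ equal to $1$.

For (3), let $d$ strands pass through the subquotients of the flags, crossing at every step. Label a strand by the index of the basis vector in its subquotient. Up and down steps preserve the labels, while a level step exchanges $p$ and $q$. So the permutation is a product of the transpositions of $\Gamma$, each taken once, which is a $d$-cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tree}]
Here $e=1$, so Lemma \ref{L:tree} applies to the gallery of Theorem \ref{T:gallery}. Compute $c(N)$ with the volume form of $\mathbf u_0$ and the basis of $N_i$ contained in $\mathbf u_{j_i}$. By Lemma \ref{L:ladder}, this is a signed sum over the labellings of a ladder with one rung for each edge of $\Gamma$. That ladder is a tree. Each upright must end with label $k$, and this determines the labels of the rungs. So $c(N)$ is, up to sign, the invariant of a tree. It equals $\kappa f$ for a non-zero integer $\kappa$, and it remains to show that $\kappa=\pm1$.

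The bases $\mathbf u_j$ span one lattice in $E$. For a derived list $N'$, compute $c(N')$ with primitive integral tensors, and let $\gamma(N')$ be the greatest common divisor of its coefficients. This number does not depend on the order of the list. It is also unchanged by adding an entry $0$, or an entry $E$, since the latter adds a new index to every Pl\"ucker coordinate. Theorem \ref{T:det} gives $\gamma(N^{(m)})=|\kappa|^m$. By Lemmas \ref{L:move} and \ref{L:derived}, a move multiplies $\gamma$ by a factor which depends only on the pair moved. The factor is $1$ for a trivial move. By Lemma \ref{L:tree}(2), it is also $1$ for the pair exchanged in a step of the gallery.

Let $w$ be the word from the proof of Theorem \ref{T:gallery}. The permutation in Lemma \ref{L:tree}(3) preserves positions within the subquotients of a run. As it is transitive, the runs are complete flags, and the bends $A_j,B_j$ are the steps. In the rational vector space with basis the letters of $w$, with $[0]=[E]=0$, consider the vectors
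\[
r_j=[A_j]+[B_j]-[A_j\cap B_j]-[A_j+B_j].
\]
If a linear form kills them, its increments along the flags are constant on strands. By transitivity the increments are all equal, and they sum to zero. So the $r_j$ span, and $q\sum_i[N_i]=\sum_jq_jr_j$ for some integers $q>0$ and $q_j$.

Fix a recipe for $w$ with $h>2\max|q_j|$. For large $m$, let $N'$ and $N''$ be the lists which it derives from $N^{(m)}$ and $N^{(m+q)}$. Then $\gamma(N'')=|\kappa|^q\gamma(N')$. At the $j$-th bend, make $q_j$ moves in $N''$ if $q_j>0$, and $-q_j$ moves in $N'$ otherwise. This does not change $\gamma$, and the two resulting lists agree up to order and entries $0$ and $E$. Hence $|\kappa|^q=1$.
\end{proof}

\subsection{The $d=2$ Case}\label{S:example}

\begin{example}
Let $f=p_Ip_J$ with $I\neq J$. The lines in the list $N$ are $\langle e_1\rangle$ at the positions in $I\setminus J$, and $\langle e_2\rangle$ at those in $J\setminus I$. After the entries $0$ and $E$ are swapped aside, $b(w)$ counts how often these two sets alternate around the circle. Proposition \ref{P:bends} gives $b(w)\leq2$, which says that $I$ and $J$ are noncrossing.
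\end{example}

\begin{example}
Let $f$ be a cluster variable of degree $2$. Its gallery has three steps, so it consists of the lines spanned by $e_1$, $e_2$ and $e_1+e_2$. The positions $i$ with $\dim N_i=1$ therefore fall into three cyclic intervals. For $\Gr(3,6)$ and the intervals $12$, $34$, $56$, the determinant is $\pm\det(v_1\times v_2,v_3\times v_4,v_5\times v_6)$, one of the two quadratic cluster variables found in \cite{Scott}.
\end{example}

\subsection{Reduction to a Planar Chart}\label{S:planar}

We return to an arbitrary cluster monomial, and lengthen the gallery of Theorem \ref{T:gallery} by \emph{stationary} steps, which repeat a flag. At the start we insert $\nu$ of them, whose types form a reduced word for the longest permutation. At the flag $F_{j_i}$ we insert, for each $i$ in turn, stationary steps of types
\begin{equation}\label{E:brackets}
(1)\,(2,1)\cdots(a_i-1,\dots,1).
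\end{equation}
Let $i_1,\dots,i_J$ be the resulting sequence of types. Let $X$ be the Bott--Samelson variety of sequences of flags which start at $F_0$ and whose $j$-th step changes at most the member of dimension $i_j$. Our gallery is a point $\gamma\in X$. Every point of $X$ determines a list, by taking the members in the places of the $N_i$.

Take $F_0$ to be the standard flag. Let $\sB$ be its stabiliser, with unipotent radical $\sU$, and let $w_0$ be the matrix of the longest permutation. Let $y_i(s)$ be the elementary matrix with $e_i\mapsto e_i+se_{i+1}$, and put $g_j=y_{i_{\nu+1}}(s_{\nu+1})\cdots y_{i_j}(s_j)$. There is an open chart $\sU\times\C^{J-\nu}\subseteq X$ on which the $j$-th flag, for $j\geq\nu$, is $uw_0g_jF_0$.

For each $i$ with $a_i>0$, take the vectors $g_je_1$ at the start of \eqref{E:brackets} and at the end of each bracket. If all $s_j\neq0$, they form a triangular basis of the $i$-th subspace, up to the action of $uw_0$. Let $P(s)\in\cA(a)$ be the wedge product of all the resulting vectors $g_je_1\otimes v_i$. Then $P(s)$ is proportional to $c$ of the list at $(u,s)$. In the ladder of Lemma \ref{L:ladder}, every rung joins neighbouring uprights, and the leaves lie on the first upright in their correct order. So \emph{every non-zero coefficient of $P$ is, up to sign, the invariant of a planar web}.

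For $\mu\in\Z^{J-\nu}$, let $\mathrm{in}_\mu P$ be the sum of the terms of $P$ of lowest $\mu$-weight.

\begin{lemma}\label{L:initial}
There is a $\mu$ such that every coefficient of $\mathrm{in}_\mu P$ is a multiple of $f$.
\end{lemma}

\begin{proof}
We use the familiar principle that the poles of the invariant volume form of a torus are toric, cf.\ \cite[Section 1]{GHK}. If the last flag is $gF_0$, let $\Delta$ be the product of the lower left minors of $g$ of sizes $1,\dots,d-1$. By \cite[Proposition 2.2.2]{BK}, there is a top form $\Omega$ on $X$ without zeros, whose polar divisor is $\{\Delta=0\}$ plus the $J$ divisors on which a step is stationary. The chart is an affine space on which the only poles are $s_j=0$. So after scaling,
\[
\Omega=du\wedge\Omega_T,\qquad\Omega_T=\bigwedge\nolimits_j\frac{ds_j}{s_j}.
\]

Near $\gamma$, take $g$ lower unitriangular with entries $g_{pq}$, $p>q$. Let $\epsilon_1,\epsilon_2,\dots$ be local equations for the stationary divisors through $\gamma$. These meet transversally in the Bott--Samelson variety $X_0$ of the original gallery, of dimension $\ell$. We claim that the map from $X_0$ to the last flag is a submersion at $\gamma$. The parabolic subgroup which fixes the common members of $F_{j-1}$ and $F_j$ acts on the tail $F_j,\dots,F_\ell$. A matrix which is orthogonal to all these parabolic subalgebras is nilpotent and preserves every flag. It is zero by Theorem \ref{T:gallery}, which proves the claim.

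Thus the $g_{pq}$ and the $\epsilon_r$ are part of a coordinate system at $\gamma$. Their zero locus has dimension $\ell-\nu\leq\dim\sB-e$. It contains the orbit $\sB\gamma$, which has at least this dimension. So near $\gamma$ the zero locus is this orbit. Moreover, $\gamma$ has trivial stabiliser in $\sU$.

Choose a small smooth slice $S$ to $\sU\gamma$ at $\gamma$. The $g_{pq}$ and $\epsilon_r$ remain part of a coordinate system on $S$. Contracting $\Omega$ with the vector fields of $\sU$ gives
\[
\Omega_T|_S=\frac{\text{a nowhere vanishing top form}}{\Delta\prod_r\epsilon_r}.
\]
Substitute $\epsilon_1=\tau$, $\epsilon_r=\tau\epsilon_r'$ for $r>1$, and $g_{pq}=\tau^{p-q}g'_{pq}$. The polynomial $\Delta$ is homogeneous of degree $\sum_rr(d-r)=\sum_{p>q}(p-q)$ for these weights. So the pulled back form has a simple pole along $\tau=0$.

Near a general point $b$ of this divisor, write $s_j=\tau^{\mu_j}(\sigma_j(b)+O(\tau))$. Under the map $(\lambda,b)\mapsto(\lambda^{\mu_j}\sigma_j(b))_j$, the form $\Omega_T$ pulls back to $d\lambda/\lambda$ times the residue, which is non-zero. So this map has Zariski dense image in the torus. In particular $(\mathrm{in}_\mu P)(\sigma(b))\neq0$ for general $b$, and this vector spans the limit of the line $\C P(s)$ as $\tau\to0$. On the other hand, the point of $S$ tends to a point of $\sB\gamma$, whose list is isomorphic to $N$. So the limiting line is $\C f$. By density, $\mathrm{in}_\mu P$ takes all its values in $\C f$.
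\end{proof}

This already shows that a non-zero multiple of $f$ is a planar web. To fix the multiple we need one more lemma. For $\phi\in\Inv(a)$, let $\phi(s)$ be its value on the vectors $g_je_1$ above, so that $P=\sum_Z\theta_Z(s)\rho_Z$.

\begin{lemma}\label{L:vertex}
The space $\Inv(a)$ is spanned by integral forms $\phi$ such that $\phi(s)$ has coefficient $\pm1$ at every vertex of its Newton polytope.
\end{lemma}

\begin{proof}
Let $U'$ be the upper unitriangular group of size $d+kd$, with Chevalley subgroups $x_i(t)$. To a module $Y$ over its preprojective algebra belongs a function $\varphi_Y\in\Z[U']$. The coefficient of $\prod t_j^{h_j}$ in $\varphi_Y(x_{i_1}(t_1)x_{i_2}(t_2)\cdots)$ is the Euler characteristic of the variety of filtrations of $Y$ with semisimple layers $S_{i_1}^{h_1},S_{i_2}^{h_2},\dots$, see \cite[Section 1]{GLSgen}.

We recall the standard argument that the vertex coefficients of this polynomial are $1$. Given two such filtrations, their termwise sum and intersection are again such filtrations, with the same average exponent $h$. So at a vertex of the convex hull of the exponents of filtrations, the filtration is unique. That convex hull is therefore the Newton polytope, and its vertices have coefficient $1$.

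The dual semicanonical basis of $\C[U']$ consists of functions $\varphi_Y$. It is a weight basis, compatible with the kernels of all powers of the left and right Chevalley derivations, see \cite[Sections 1.4 and 3.2]{Kamnitzer}. View $\phi\in\Inv(a)$ as a multilinear function of the last $kd$ columns, in reverse order, of the top $d$ rows of a matrix in $U'$. This embeds $\Inv(a)$ in the degree $k$ part of the coordinate ring of $\Gr(d,d+kd)$, and both are cut out in $\C[U']$ by weight conditions and such kernels. Hence $\Inv(a)$ is spanned by functions $\varphi_Y$.

It remains to write $\phi(s)$ in terms of a product of Chevalley generators. Store the columns of $g_j$, in reverse order, in the first $d$ columns, so that $y_i(s)$ acts as $x_{d-i}(s)$. When the $r$-th of our $kd$ vectors appears in column $d$, copy it to column $d+kd+1-r$ by $x_dx_{d+1}\cdots x_{d+kd-r}$, with new independent parameters. Multiply the first of these parameters by $\tau^{kd-r}$ and divide the last by it. As $\tau\to0$, the last $kd$ columns tend to our vectors, each multiplied by a monomial in the new parameters. So if $\phi(s)\neq0$, then up to sign and a monomial it is an initial form of a polynomial whose vertex coefficients are $1$.
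\end{proof}

\begin{proof}[Proof of Theorem \ref{T:web}]
Take $\mu$ as in Lemma \ref{L:initial}, and let $h$ be a vertex of the Newton polytope of $\mathrm{in}_\mu P$. It is also a vertex for $P$. The coefficient of $s^h$ in $P$ is, up to sign, the invariant of a planar web. It equals $\kappa\rho_M$ for a non-zero integer $\kappa$. So $s^h$ occurs in $\theta_M(s)$ with coefficient $\kappa$, and in no other $\theta_Z(s)$.

Choose $\phi$ as in Lemma \ref{L:vertex} whose coefficient $\lambda$ of $\theta_M$ is non-zero. By Proposition \ref{P:basis}, $\lambda$ is an integer. The Newton polytope of $\phi(s)$ lies in that of $P$, and $s^h$ occurs in $\phi(s)$ with coefficient $\kappa\lambda$. So $h$ is a vertex for $\phi(s)$, and $\kappa\lambda=\pm1$. Therefore $\kappa=\pm1$, and Theorem \ref{T:cluster} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACFGS} J.~August, M.-W.~Cheung, E.~Faber, S.~Gratz, S.~Schroll, \emph{Categories for Grassmannian cluster algebras of infinite rank}, arXiv:2007.14224.

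\bibitem{BCGMMW} E.~Banaian, E.~Catania, C.~Gaetz, M.~Moore, G.~Musiker, K.~Wright, \emph{Twists, higher dimer covers, and web duality for Grassmannian cluster algebras}, arXiv:2507.15211.

\bibitem{BGL} P.~Baumann, S.~Gaussent, P.~Littelmann, \emph{Bases of tensor products and geometric Satake correspondence}, J. Eur. Math. Soc. 26 (2024).

\bibitem{BKK} P.~Baumann, J.~Kamnitzer, A.~Knutson, \emph{The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures}, Acta Math. 227 (2021).

\bibitem{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{CKM} S.~Cautis, J.~Kamnitzer, S.~Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

\bibitem{CDFL} W.~Chang, B.~Duan, C.~Fraser, J.-R.~Li, \emph{Quantum affine algebras and Grassmannians}, Math. Z. 296 (2020).

\bibitem{Deodhar} V.~Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).

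\bibitem{Dolgachev} I.~Dolgachev, \emph{Lectures on invariant theory}, Cambridge University Press, 2003.

\bibitem{FP} S.~Fomin, P.~Pylyavskyy, \emph{Tensor diagrams and cluster algebras}, Adv. Math. 300 (2016).

\bibitem{FK} B.~Fontaine, J.~Kamnitzer, \emph{Cyclic sieving, rotation, and geometric representation theory}, Selecta Math. 20 (2014).

\bibitem{FKK} B.~Fontaine, J.~Kamnitzer, G.~Kuperberg, \emph{Buildings, spiders, and geometric Satake}, Compos. Math. 149 (2013).

\bibitem{Fraser} C.~Fraser, \emph{Braid group symmetries of Grassmannian cluster algebras}, Selecta Math. 26 (2020).

\bibitem{FLL} C.~Fraser, T.~Lam, I.~Le, \emph{From dimers to webs}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{GLSgen} C.~Gei\ss, B.~Leclerc, J.~Schr\"oer, \emph{Generic bases for cluster algebras and the Chamber Ansatz}, J. Amer. Math. Soc. 25 (2012).

\bibitem{GLSfact} C.~Gei\ss, B.~Leclerc, J.~Schr\"oer, \emph{Factorial cluster algebras}, Doc. Math. 18 (2013).

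\bibitem{GHK} M.~Gross, P.~Hacking, S.~Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem{JKS} B.~T.~Jensen, A.~King, X.~Su, \emph{A categorification of Grassmannian cluster algebras}, Proc. Lond. Math. Soc. 113 (2016).

\bibitem{Kamnitzer} J.~Kamnitzer, \emph{Perfect bases in representation theory: three mountains and their springs}, arXiv:2201.02289.

\bibitem{LY} I.~Le, E.~Y{\i}ld{\i}r{\i}m, \emph{Cluster categorification of rank 2 webs}, arXiv:2402.14501.

\bibitem{RSV} L.~Ren, M.~Spradlin, A.~Volovich, \emph{Symbol alphabets from tensor diagrams}, arXiv:2106.01405.

\bibitem{Ringel} C.~M.~Ringel, \emph{Exceptional modules are tree modules}, Linear Algebra Appl. 275/276 (1998).

\bibitem{Schofield} A.~Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. 43 (1991).

\bibitem{Scott} J.~Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. 92 (2006).

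\bibitem{Spaltenstein} N.~Spaltenstein, \emph{The fixed point set of a unipotent transformation on the flag manifold}, Indag. Math. 38 (1976).

\end{thebibliography}

\end{document}
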